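\documentclass[11pt,letterpaper]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\setlist{nosep}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Nb}{\bar N}

\title{Dynamically optimal red-black trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In FOCS 1978, Guibas and Sedgewick introduced the red-black tree, now the standard balanced binary search tree. We prove that dynamic optimality holds for this class. Our structure, the \emph{StretchTree}, is a randomized online algorithm that holds a red-black tree on $n$ keys at the end of every search. On every sequence of $\Omega(n\log n)$ searches, its expected cost is within a constant factor of the best offline algorithm that keeps a red-black tree. Both algorithms obey exactly the same invariant, and both pay for pointer moves, rotations and recolorings. We also show that the same statement with free recoloring would imply the dynamic optimality conjecture for unrestricted binary search trees.
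\end{abstract}

\section{Introduction}

The dynamic optimality conjecture~\cite{ST85a} asks for an online binary search tree (BST) that is as fast, up to a constant factor, as the best offline BST on every long sequence of searches. Iacono and Pareek~\cite{IP26} proposed asking this question inside a class of balanced trees: fix a balance invariant, and allow every restructuring that respects it. They answered it for weight-balanced trees, by giving a $BB[\frac1{729}]$-tree that is $O(1)$-competitive against $BB[\alpha]$-trees for each constant $\alpha$. This paper answers it for red-black trees.

\paragraph{The red-black tree.}
We use the textbook definition~\cite{GS78}.

\begin{definition}\textbf{Red-black trees and 2-3-4 trees.}
A red-black tree is a BST whose nodes are colored red or black. The root is black, no red node has a red child, and all paths from the root to a missing child contain the same number of black nodes. Merging each black node with its red children gives a 2-3-4 tree, in which every internal node has two, three or four children and all leaves have the same depth.
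\end{definition}

The keys are $1,\dots,n$. The leaves (missing children) are numbered $0,\dots,n$, so key $x$ lies between leaves $x-1$ and $x$. The \emph{levels} of a 2-3-4 tree are numbered upward, with the leaves at level $0$.

\paragraph{The model.}
An algorithm executes a sequence $X=\langle x_1,\dots,x_m\rangle$ of searches with one pointer. At unit cost it starts a search at the root, moves to a parent or child, rotates the current node with its parent, or recolors the current node. The pointer must visit the searched key, and the tree must be a red-black tree when the search ends. We cannot require this after every step, because a single recoloring generally breaks the invariant. As usual, the computation that selects the steps is free. Let $OPT(X)$ be the least cost of an offline algorithm that may choose its initial tree. Note that $OPT(X)\ge m$.

\begin{theorem}\label{t:main}\textbf{Red-black trees are dynamically optimal.}
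There is a randomized online red-black tree algorithm whose expected cost on every sequence $X$ is $O(OPT(X)+n\log n)$.
\end{theorem}

\paragraph{What makes this class different.}
Suppose that two keys near the middle of the key space, at distance $r$, are searched alternately. A $BB[\alpha]$-tree pays $\Theta(\log\frac nr)$ per search~\cite{IP26}. A red-black tree pays $\Omega(\log n)$ when $r=1$, but can pay $O(1)$ once $r\ge\sqrt n$. To do so it \emph{stretches} the gap between the keys by building it from nodes with two children, and packs the rest into nodes with four children. The gap is then as tall as the whole tree.

Stretching is an investment. It can cost a power of $n$, it can be done in part, and it can be kept for later. It also makes the tree taller, which hurts every other gap. An online algorithm must therefore decide what to stretch and what to pack again, at all levels at once. It cannot afford to lose a constant factor in the number of nodes per level, since such losses multiply from level to level and change the threshold $\sqrt n$. We give no closed formula for $OPT(X)$, and instead compare with the offline tree directly.

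\paragraph{Lower bound.}
We index the levels of the offline tree by their number of nodes, which is stable even when the height changes. We then prove a dichotomy for any two keys. Either the offline algorithm pays for one of them being deep, or the gap between them contains many nodes on every sufficiently wide level.

\paragraph{Upper bound.}
The StretchTree has three layers. The \emph{plan} records which leaves are stretched at which levels. The \emph{skeleton} is a 2-3-4 tree that follows the plan. Recently searched keys are lifted through the skeleton by local changes that can be undone. When two lifted keys collide, the gap between them is reported to the plan. The plan responds with $O(1)$ expected work: it may stretch that gap, and it may discard all stretching above a random level.

The main step is to show that this constant amount of work suffices. If collisions in a gap cost us $\delta$ but are cheap for the offline tree, then typically the offline tree has $2^{\Omega(\delta)}$ times as many nodes in the gap as the plan does. A packing lemma shows that such gaps occupy very little of the plan, so the random discards rarely hit them.

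\paragraph{Free colors.}
One could instead ask only that the tree \emph{can} be colored, and charge nothing for recoloring. Section~\ref{s:free} shows that Theorem~\ref{t:main} for that model would imply the unrestricted conjecture. We do not resolve the unrestricted conjecture. We also leave open a deterministic version of Theorem~\ref{t:main}, and the same question for AVL trees.

\subsection{Related work}

\paragraph{Dynamic optimality for binary search trees.}
Tango trees are $O(\log\log n)$-competitive~\cite{DHIP07}. Recently, splay trees were shown to be competitive with ratio $\tilde O(\log\log n)$~\cite{CHH26}. For Greedy, the ratio $2^{O(\sqrt{\log\log n})}$~\cite{GPSW26} was improved to $O(\log\log n)$~\cite{Lew26}. None of these structures keeps a balance invariant at every node.

\paragraph{Dynamic optimality under a balance invariant.}
The closest work is~\cite{IP26}. Our rule that a searched key displaces older keys from nearby buckets is adapted from its PopTree. In that paper the online tree may be less balanced than its competitor, and the optimum does not depend on $\alpha$ beyond a constant factor. For red-black trees the exact invariant matters, as the threshold $\sqrt n$ shows.

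Bose, Dou\"ieb and Langerman~\cite{BDL08} proved that the working-set bound is the optimum for a class of weakly balanced skip lists, and drew consequences for B-trees and their binary representations. That bound is not the optimum for red-black trees, since it allows two adjacent keys to alternate at constant cost. Georgakopoulos~\cite{Geo04} proved that splay trees, which are not themselves balanced, are competitive against a class of balanced trees.

\paragraph{Paging and tight rebalancing.}
The plan resembles a cache. Our analysis borrows the ideas of comparing caches of different sizes~\cite{ST85b} and of memoryless random eviction~\cite{RS94}. Here the extra capacity comes from the surplus of offline nodes in a gap, not from a weaker invariant. The skeleton spreads a summable amount of slack over the levels, an idea used by Andersson and Lai~\cite{AL90} for trees of nearly minimum height.

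\paragraph{Organization of the paper.}
Section~\ref{s:lower} bounds what the offline algorithm must pay. In Section~\ref{s:upper} we present and analyze the plan, turn it into a tree, and prove Theorem~\ref{t:main}. Section~\ref{s:free} treats free colors.

\section{Lower Bound}\label{s:lower}

From here until Section~\ref{s:free}, a \emph{node} is a node of a 2-3-4 tree. We identify it with its level and its interval of leaves. A key $x$ \emph{separates} a level if leaves $x-1$ and $x$ lie in different nodes of that level. We call $0$ and $n+1$ \emph{sentinels}. For $0\le x<z\le n+1$, the \emph{gap} between $x$ and $z$ is the set of leaves $\{x,\dots,z-1\}$.

\subsection{Costs in the 2-3-4 tree}

\begin{lemma}\label{l:cost}\textbf{Steps and nodes.}
\begin{enumerate}[label=(\alph*)]
\item A search of cost $k$ removes at most $k$ nodes and creates at most $k$ nodes. When it begins, the searched key is in a node of depth less than $k$.
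\item A set of $k$ nodes that is closed under taking ancestors can be replaced at cost $O(k)$ by any other nodes that form a 2-3-4 tree with the subtrees hanging below it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At most $k$ BST nodes are visited, and the visited set is closed under ancestors at all times. An unvisited BST node therefore keeps its subtree and all colors in it. A 2-3-4 node is determined by the colored subtree of its black BST node.

(b) The set holds at most $3k$ keys, which form a connected top part of the BST. With $O(k)$ steps we rotate this part into a path and then into any desired shape~\cite{CW82}. One traversal recolors it.
\end{proof}

\subsection{Levels by width}

Fix $X$ and an optimal offline execution. At the time of a search, \emph{the offline tree} means its tree just before that search. Let $H^*$ be the level of its root, and let $d_{\max}=\lfloor\log_4(n+1)\rfloor$.

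For each $0\le d\le d_{\max}$ we keep a level $j(d)$ of the offline tree whose set of nodes $P_d$ satisfies
\begin{equation}\label{e:width}
\tfrac12\,4^d\le |P_d|\le 8\cdot4^d .
\end{equation}
Initially, and whenever \eqref{e:width} fails, we set $j(d)$ to the highest level with at least $4^d$ nodes. That level has fewer than $4^{d+1}$ nodes. A \emph{departure} is the event that a node leaves some $P_d$.

\begin{lemma}\label{l:depart}\textbf{Few departures.}
There are $O(OPT(X))$ departures.
\end{lemma}

\begin{proof}
By \eqref{e:width}, a level equals $j(d)$ for at most three values of $d$ at a time. So each node removed by the offline algorithm causes at most three departures. Resetting $j(d)$ causes at most $8\cdot4^d$ departures. It happens only after at least $4^d/2$ nodes have been created or removed on that level since it was chosen. Now apply Lemma~\ref{l:cost}(a).
\end{proof}

If every node above level $j(d)$ had four children, that level would be at depth about $d$. We denote the excess by
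\[
\lambda(d)\coloneqq H^*-j(d)-d .
\]

\begin{lemma}\label{l:lambda}\textbf{Excess depth.}
\begin{enumerate}[label=(\alph*)]
\item $0\le\lambda(d)\le d+3$.
\item If $d'\le d+1$, then $\lambda(d')\le\lambda(d)+5$.
\item Let $v_1,\dots,v_k$ be nodes with disjoint leaf sets, where $v_s\in P_{d_s}$. If the values $\lambda(d_s)$ differ by at most $b$, then $\sum_s4^{-d_s}\le8\cdot4^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Going down one level multiplies the number of nodes by between $2$ and $4$. With \eqref{e:width}, this gives (a).

For (b), if $j(d')\ge j(d)$ then $|P_d|\le4^{j(d')-j(d)}|P_{d'}|$, so $\lambda(d')\le\lambda(d)+2$. Otherwise $2^{j(d)-j(d')}\le|P_{d'}|/|P_d|\le16\cdot4^{d'-d}$, so $\lambda(d')-\lambda(d)\le4+d'-d\le5$.

For (c), let $d$ be the $d_s$ with the highest level. Disjoint descendants of a node of level $j$ have $\sum4^{\text{level}}\le4^j$. Hence $\sum_s4^{j(d_s)}\le8\cdot4^{d+j(d)}$. Finally, $d_s+j(d_s)\ge d+j(d)-b$ for every $s$.
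\end{proof}

\subsection{Deep keys and wide gaps}

For a key $x$, let $D(x)$ be the least $D\in\{0,\dots,d_{\max}+1\}$ such that $x$ separates $P_d$ for all $D\le d\le d_{\max}$. For a sentinel, let $D(x)=0$.

\begin{lemma}\label{l:wide}\textbf{Shallow keys enclose many nodes.}
If $D(x),D(z)\le D$ and $D+3\le d\le d_{\max}$, then the gap between $x$ and $z$ contains at least $2^{d+\lambda(d)-2D-3}$ nodes of $P_d$.
\end{lemma}

\begin{proof}
The gap contains a node of $P_D$. Since $|P_d|>|P_D|$, we have $j(d)<j(D)$, so this node has at least $2^{j(D)-j(d)}$ descendants in $P_d$. By Lemma~\ref{l:lambda}(a), $j(D)\ge H^*-2D-3$.
\end{proof}

Let $D^{\max}_t$ be the largest value of $D(x_t)$ from the time of search $t$ until the next search for the same key, or until the end if there is none.

\begin{lemma}\label{l:deep}\textbf{The offline algorithm pays for deep keys.}
$\sum_tD^{\max}_t=O(OPT(X))$.
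\end{lemma}

\begin{proof}
Let search $t$ have offline cost $k$. By Lemma~\ref{l:cost}(a), when it begins $x_t$ separates every level with more than $4^{k-1}$ nodes, so $D(x_t)\le k$.

Suppose that $D(x_t)=D'>k$ at a later time in the period. Then $x_t$ does not separate $P_{D'-1}$. It also does not separate $P_d$ for any $d\le D'-4$, as these levels have fewer nodes and so are higher. For each $k\le d\le D'-4$, a node with $x_t$ at one of its ends has thus departed from $P_d$ during the period. Each departure is counted for at most two keys, and Lemma~\ref{l:depart} finishes the proof.
\end{proof}

\section{Upper Bound}\label{s:upper}

We first study the plan on its own, in Sections~\ref{s:plan}--\ref{s:deficit}. Sections~\ref{s:skel}--\ref{s:tree} build the tree.

\subsection{The plan}\label{s:plan}

The plan consists of a set $Z_j$ of \emph{stretched} leaves for each level $j\ge0$. All these sets start empty. Each leaf $y$ has weights
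\[
w_0(y)=1,\qquad
w_{j+1}(y)=\begin{cases}w_j(y)/2&\text{if }y\in Z_j,\\ w_j(y)/4&\text{otherwise.}\end{cases}
\]
For a set $I$ of leaves, $w_j(I)=\sum_{y\in I}w_j(y)$ is the intended number of level-$j$ nodes in $I$. Let $N_j$ be the total weight at level $j$. Let $H$ be the least $j$ with $N_j\le1$, so that $N_H>\frac14$. Define
\[
M_j\coloneqq4^jN_j,\qquad \Lambda(j)\coloneqq\sum_{i=j}^{H-1}\frac{w_i(Z_i)}{N_i}.
\]
From the definition of the weights,
\begin{equation}\label{e:mass}
4^jw_j(y)=1+\sum_{i<j:\ y\in Z_i}4^iw_i(y),
\qquad\text{and}\qquad
1\le M_H/M_j\le4^{\Lambda(j)}\quad(j\le H).
\end{equation}

Each level also has a reference value $\Nb_j$, initially $N_j$. A \emph{flush at level $i$} empties $Z_j$ for all $j\ge i$, and then sets $\Nb_j\gets N_j$ for all $j\ge i$. Flushes are the only way in which stretched sets shrink. So as long as there is no flush at a level $\le j$, the set $Z_j$ and the weights $w_j(y)$ only grow, and $\Nb_j$ is fixed.

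\paragraph{Requests.}
Each search makes at most one \emph{request}, which is a gap $G$ and may depend on earlier random choices. Let $\ell$ be the highest level with $w_\ell(G)\ge1$. The \emph{deficit} of the request is $\delta\coloneqq H-\ell$. All our requests will have $\delta\ge\delta_0$, where $\delta_0$ is a sufficiently large absolute constant.

The \emph{level} of the request is the highest $j\le H-\frac54\delta$ such that
\[
c\coloneqq w_j(G\setminus Z_j)\ge N_j^{1/20}.
\]
If there is no such level, the request is \emph{idle} and its level is $j=0$. Put
\[
\Lambda\coloneqq\Lambda(j),\qquad \pi\coloneqq\min(1,\delta/\Lambda),\qquad d\coloneqq\lfloor\log_4\Nb_j\rfloor ,
\]
where $\pi=1$ if $\Lambda=0$. The plan then performs at most one of the following actions.
\begin{itemize}
\item \textbf{Purchase.} With probability $\pi/c$, unless the request is idle, set $Z_j\gets Z_j\cup G$. If now $N_i>2\Nb_i$ for some $i$, perform a \emph{forced flush} at the lowest such level.
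\item \textbf{Random flush.} For each $j\le i<H$, with probability $\pi/(4N_i)$, flush at level $i$.
\end{itemize}
These probabilities sum to at most one, since $c\ge2$, $N_{H-1}>1$ and $N_i\ge2N_{i+1}$. Between requests we always have $\Nb_j\le N_j\le2\Nb_j$.

\begin{lemma}\label{l:size}\textbf{The size of a request.}
Let $e=H-j$. Then $e\ge\delta$, and
\[
2^{e-\delta}\le w_j(G)\le2^{e-3\delta/4+5},\qquad \tfrac e2-2\le d\le e\le d+\Lambda+3 .
\]
\end{lemma}

\begin{proof}
We have $j\le\ell$ and $1\le w_\ell(G)<4$. Going down a level multiplies a weight by between $2$ and $4$. This gives the lower bound on $w_j(G)$. It also gives the upper bound when $e\le e_0\coloneqq\lceil\frac54\delta\rceil$.

Let $e>e_0$. At level $H-e_0$ the weight of $G$ is at most $2^{2e_0-2\delta+2}$. Consider a level $i=H-e'$ with $e_0\le e'<e$. It was not chosen, so $w_i(G\setminus Z_i)<N_i^{1/20}\le2^{e'/10}$, whereas $w_i(G)\ge2^{e'-\delta}\ge2^{e'/5}$. Hence $w_i(G)\le2w_{i+1}(G)/(1-2^{-e'/10})$. For large $\delta_0$, the product of these denominators is at least $\frac12$. The last step, to level $j$, multiplies by at most $4$. Thus $w_j(G)\le2^{e+e_0-2\delta+4}$, as required.

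The bounds on $d$ follow from $2^{e-1}<N_j\le4^e$ and from $4^e=N_j(M_H/M_j)/N_H\le4^{\Lambda+1}N_j$.
\end{proof}

Let $Q$ be the sum of $c$ over all purchases that are made.

\begin{lemma}\label{l:budget}\textbf{The plan does little work.}
We have $\E[Q]\le m$ and $\E\sum\pi\Lambda\le6m$, where the sum is over all requests. Each of the following is $O(Q)$:
\begin{enumerate}[label=(\alph*)]
\item the total weight added to and removed from the sets $Z_j$;
\item the total variation of all the $N_j$;
\item the sum of $N_i$ over all forced flushes, where $i$ is the level of the flush.
\end{enumerate}
\end{lemma}

\begin{proof}
A request adds at most $\pi\le1$ to $Q$ in expectation. A purchase at level $j$ raises $N_{j+r}$ by at most $c/2^{r+1}$ for each $r\ge1$. So it raises $\sum_iN_i$ by at most $c/2$, and it raises $\Phi\coloneqq\sum_iw_i(Z_i)$ by at most $3c/2$. Flushes only lower these quantities, and never below their initial values. This proves (a) and (b). At a forced flush, $N_i<2(N_i-\Nb_i)$, and $N_i-\Nb_i$ is the growth of $N_i$ since $\Nb_i$ was last set. This proves (c).

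A flush at level $i$ lowers $\Phi$ by at least $w_i(Z_i)$. Hence a request changes $\Phi$ by at most $\frac32\pi-\frac14\pi\Lambda$ in expectation. Since $\Phi$ starts at zero and stays nonnegative, $\E\sum\pi\Lambda\le6m$.
\end{proof}

\subsection{Pages}

The notions in this section are used only in the analysis. For a request whose gap lies between $x$ and $z$, put
\[
D\coloneqq\max(D(x),D(z)),\qquad \lambda\coloneqq\lambda(d),\qquad \sigma\coloneqq\delta+\lambda .
\]
The request is \emph{good} if $\Lambda\le\sigma/20$ and $D\le\sigma/20$.

\begin{lemma}\label{l:good}\textbf{The offline tree has a surplus in good gaps.}
A good request is not idle, and its gap contains at least $2^{\sigma/2}w_j(G)$ nodes of $P_d$. The integer $a\coloneqq\lfloor\log_2w_j(G)\rfloor-d$ satisfies $|a|\le\sigma$.
\end{lemma}

\begin{proof}
Lemmas~\ref{l:size} and~\ref{l:lambda}(a) give $d\ge\delta/2-2$ and $d\ge\lambda-3$. So $d\ge(\sigma-7)/3\ge D+3$, and Lemma~\ref{l:wide} applies. By Lemma~\ref{l:size},
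\[
2^{d-\delta}\le w_j(G)\le2^{d+\Lambda-3\delta/4+8}.
\]
This bounds $a$. It also shows that the number of nodes of $P_d$ in $G$, divided by $w_j(G)$, is at least
\[
2^{\lambda+3\delta/4-\Lambda-2D-11}\ge2^{3\sigma/5-11}\ge2^{\sigma/2}.
\]
This is impossible for $j=0$, because $w_0(G)=|G|$.
\end{proof}

A \emph{page} is a purchase made at a good request. A page $A$ inherits the values $G_A,j_A,c_A,d_A,\sigma_A$ of its request, and $\Nb_A\coloneqq\Nb_{j_A}$. We use the following terms.
\begin{itemize}
\item Its \emph{type} is the pair $(\sigma_A,a)$, with $a$ as in Lemma~\ref{l:good}.
\item Its \emph{own set} is the set of leaves that it added to $Z_{j_A}$.
\item Its \emph{witnesses} are the nodes of $P_{d_A}$ that were inside $G_A$ when it was bought.
\item It is \emph{live} until the next flush at a level $\le j_A$.
\item Its \emph{clock} is the sum of $\pi$ over the requests made after it whose level is at most $j_A$.
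\end{itemize}
Live pages on one level have disjoint own sets and the same value of $d_A$. The current weight of a live page's own set is at least $c_A$.

A node of $P_d$ is declared \emph{lost} in three situations: when it departs, at a forced flush at a level $i$ with $4^d\le N_i$, and at the end of the sequence. The last two declarations are made while the affected pages are still live. A page ended by a forced flush therefore loses all its witnesses first. By Lemmas~\ref{l:depart} and~\ref{l:budget}, the number $L$ of these declarations satisfies
\begin{equation}\label{e:lost}
\E[L]=O(OPT(X)+n).
\end{equation}
A page \emph{fails} if more than half of its witnesses are lost while it is live. It is \emph{active} if it is live, has not failed, and its clock lies in $[\Nb_A/20,\ \Nb_A/10)$.

\begin{lemma}\label{l:stab}\textbf{Pages through one leaf.}
Consider live pages of one level $j$ and one type $(\sigma,a)$ whose gaps contain a common leaf $y$. Then $\sum_Ac_A\le2^{d+a+2}$, where $d$ is their common value of $d_A$.
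\end{lemma}

\begin{proof}
Let $B$ be a page whose gap extends farthest to the left. No page bought after $B$ has an own leaf at or to the left of $y$. So all own leaves on that side lie in $G_B$ and belong to pages bought no later than $B$. They contribute at most the weight of $G_B$ when $B$ was bought, which is less than $2^{d+a+1}$. The right side is symmetric.
\end{proof}

\begin{lemma}\label{l:fail}\textbf{Failures are paid for.}
The sum of $\sigma_A^2c_A$ over all pages that fail is $O(L)$.
\end{lemma}

\begin{proof}
A page of type $(\sigma,a)$ has at least $2^{\sigma/2+d_A+a}$ witnesses. Charge $2\sigma^2c_A/2^{\sigma/2+d_A+a}$ to each witness lost while the page is live. This covers every page that fails.

Suppose that $v\in P_d$ is lost. The pages that charge it contain $v$ in their gaps and have $d_A=d$. Between requests, a level $j$ with $\lfloor\log_4\Nb_j\rfloor=d$ has $4^d\le N_j<8\cdot4^d$, so there are at most three such levels. By Lemma~\ref{l:stab}, each type charges at most $24\sigma^22^{-\sigma/2}$. There are at most $3\sigma$ types for each $\sigma$, so the total charge is $O(1)$.
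\end{proof}

The next lemma is the core of the analysis. Fix a request, good or not, with values $j,d,\Lambda,\lambda$. For each integer $s$, let
\[
Y(s)\coloneqq\sum\bigl\{\,c_A/\Nb_A\ :\ A\text{ is active just before the request},\ j_A\ge j,\ \sigma_A=s\,\bigr\}.
\]

\begin{lemma}\label{l:pack}\textbf{Active pages take little room.}
For an absolute constant $C$,
\[
Y(s)\le\min\bigl(2\Lambda,\ Cs\,2^{-s/2}(1+\Lambda+\lambda)\bigr).
\]
\end{lemma}

\begin{proof}
The live pages of level $i$ have $\sum c_A\le w_i(Z_i)$, and $\Nb_i\ge N_i/2$. This gives the first bound.

\emph{Grouping.} For the second bound, use the current values of $M$ and $\lambda(\cdot)$ to define
\[
u(A)\coloneqq\lfloor\log_2(M_H/M_{j_A})\rfloor+\lambda(d_A).
\]
Since $j_A\ge j$, we have $d_A\le d+1$. By \eqref{e:mass} and Lemma~\ref{l:lambda}(b), $0\le u(A)\le2\Lambda+\lambda+5$. Group the pages by $u(A)$, by type, and by $j_A\bmod3$. There are $O(s(1+\Lambda+\lambda))$ groups. It suffices to show that each contributes $O(2^{-s/2})$.

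Fix a group, of type $(s,a)$, and take pages $A,B$ in it with $j_A\le j_B$. The first term of $u(A)$ is at least that of $u(B)$. Also $d_B\le d_A+1$, so $\lambda(d_B)\le\lambda(d_A)+5$. Hence both terms of $u$ vary by at most $5$ within the group. In particular, there is a value $M$ with $4^{j_A+d_A}=\Theta(M)$ for every page in the group. Let $\mu_A$ be the value of $4^{j_A}w_{j_A}(G_A)$ when $A$ was bought. Then
\begin{equation}\label{e:geom}
\mu_A=\Theta\bigl(4^{j_A}2^{d_A+a}\bigr)=\Theta\bigl(2^{j_A+a}\sqrt M\bigr).
\end{equation}

\emph{Lower pages are older.} If $j_A<j_B$, then $j_B\ge j_A+3$, so $\Nb_A\ge4\Nb_B$. Both pages are active, so the clock of $A$ exceeds the clock of $B$. Any request that advances the clock of $A$ after $B$ is bought also advances the clock of $B$. Therefore $A$ was bought before $B$.

\emph{Covering.} Go through the group by decreasing level. Select a page if its gap is disjoint from all gaps selected so far. Assign every page $A$ to a selected page $B$ with $j_A\le j_B$ and $G_A\cap G_B\ne\emptyset$. We claim that the pages assigned to $B$ satisfy
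\[
\sum_A4^{j_A}c_A=O(\mu_B).
\]

First consider those with $G_A\subseteq G_B$. Each was bought no later than $B$. For lower levels we have just shown this, and on the same level it holds because own sets are nonempty. So all of them were live when $B$ was bought. Those on level $j_B$ have disjoint own sets inside $G_B$, and contribute at most $\mu_B$. Those on lower levels contribute at most $\mu_B$, by the identity in \eqref{e:mass} applied at that time and summed over $G_B$.

Every other assigned page contains the first or the last leaf of $G_B$. By Lemma~\ref{l:stab}, such pages on a level $i\le j_B$ contribute $O(2^{i+a}\sqrt M)$. By \eqref{e:geom}, this geometric series sums to $O(\mu_B)$, which proves the claim.

\emph{Counting witnesses.} Since $4^{j_A}\Nb_A=\Theta(M)$, the group contributes
\[
O\Bigl(\sum_{B\text{ selected}}\mu_B/M\Bigr)=O\Bigl(\sum_{B\text{ selected}}2^{d_B+a}\,4^{-d_B}\Bigr).
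\]
A selected page has not failed, so at least $\frac12\,2^{s/2+d_B+a}$ of its witnesses are still in $P_{d_B}$. The selected gaps are disjoint, and the values $\lambda(d_B)$ differ by at most $5$. Lemma~\ref{l:lambda}(c), applied to all these witnesses, bounds the last sum by $O(2^{-s/2})$.
\end{proof}

\subsection{The total deficit}\label{s:deficit}

\begin{lemma}\label{l:deficit}\textbf{Sum of the deficits.}
If $\delta_0$ is a sufficiently large absolute constant, then
\[
\E\sum_{\text{requests}}\delta=O\Bigl(OPT(X)+n+\E\sum_{\text{requests with }\delta\le20D}\sqrt{\delta D}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $S$ be the expected sum of $\sigma$ over the good requests. A good request has $\pi\ge1/\sigma$, and it creates a page with probability $\pi/c$. Hence
\[
S\le\E\sum_A\sigma_A^2c_A .
\]

Condition on the history up to the purchase of a page $A$. While $A$ is live, only a request of level at most $j_A$ can end it by a random flush. It does so with probability at most $\sum_{i\le j_A}\pi/(4N_i)\le\pi/(2\Nb_A)$, and it advances the clock by $\pi$. So with probability at least $\frac12$, no random flush ends $A$ at a request that begins with its clock below $\Nb_A/10$.

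In that event there are two possibilities. Either $A$ fails, which includes being ended by a forced flush or by the end of the sequence. Or $A$ is active at requests of level at most $j_A$ whose values $\pi$ sum to at least $\Nb_A/20-1\ge\Nb_A/40$. Summing over all pages and using Lemma~\ref{l:fail},
\begin{equation}\label{e:S}
S\le O(\E[L])+\E\sum_{\text{requests}}T,
\qquad\text{where }T\coloneqq80\,\pi\sum_{s\ge\delta_0}s^2\,Y(s).
\end{equation}
We bound $T$ by Lemma~\ref{l:pack}, in three cases.
\begin{description}
\item[The request is good.] Here $1+\Lambda+\lambda\le2\sigma$. So $T\le160\,C\sigma\sum_{s\ge\delta_0}s^32^{-s/2}$, which is at most $\sigma/2$ for large $\delta_0$. Also $\delta\le\sigma$.
\item[$\Lambda>\sigma/20$.] Here $1+\Lambda+\lambda=O(\Lambda)$, so $T=O(\pi\Lambda)$. Also $\delta\le20\min(\delta,\Lambda)=20\pi\Lambda$.
\item[$\Lambda\le\sigma/20<D$.] Here $1+\Lambda+\lambda=O(D)$ and $\delta\le20D$, so $\delta=O(\sqrt{\delta D})$. The geometric mean of the two bounds in Lemma~\ref{l:pack} gives $T=O(\pi\sqrt{\Lambda D})$. This is $O(\sqrt{\delta D})$, because $\pi\Lambda\le\delta$.
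\end{description}
The good requests contribute at most $S/2$ to the right side of \eqref{e:S}. As $S$ is finite, we can move this term to the left. The lemma follows from \eqref{e:lost} and Lemma~\ref{l:budget}.
\end{proof}

\subsection{The skeleton}\label{s:skel}

Let $K$ be the largest integer with $4^{2^K}\le n+1$, and let $i_0$ be a sufficiently large constant. We may assume $K>i_0$, since otherwise $n$ is bounded by a constant.

Put $J_K=0$. For each $i_0\le i<K$ we keep a level $J_i$ with
\begin{equation}\label{e:stage}
\tfrac12\,4^{2^i}\le N_{J_i}\le8\cdot4^{2^i}.
\end{equation}
Whenever $J_i$ is set, it is set to the highest level with $N_j\ge4^{2^i}$. \emph{Stage $i$} consists of the levels from $J_{i+1}$ up to $J_i$, so a larger index means a deeper stage. By \eqref{e:stage},
\[
J_i-J_{i+1}\ge2^i-2,\qquad H-J_i\ge2^i,\qquad H-J_{i+1}=O(2^i).
\]

The skeleton is built from the leaves upward. For $J_{i+1}\le j<J_i$, let $B_j=4^i$, except that $B_j=2^i$ for $j=J_i-1$. The nodes of level $j$ are divided into \emph{runs} of at least $B_j$ and fewer than $2B_j$ consecutive nodes. The runs of level $J_i-1$ are the \emph{buckets} of stage $i$. Each run is grouped into parents as follows.
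\begin{enumerate}
\item The first nine nodes form three triples.
\item Each remaining node gets value $\frac12$ if it meets $Z_j$, and $\frac14$ otherwise. Scanning from the left, we end a group whenever the running sum reaches or passes a new integer. Such groups have two to four nodes.
\item Two or three leftover nodes form a group. A single leftover node joins the previous group, which is split in two if it then has five nodes.
\end{enumerate}
Level $J_{i_0}$ will have $O(1)$ nodes, and above it we place any 2-3-4 tree.

A \emph{component} of $Z_j$ is a maximal interval in it. Every component contains a purchased gap, so for $j$ in stage $i$ its weight is at least
\begin{equation}\label{e:comp}
\Nb_j^{1/20}\ge8^i .
\end{equation}

\begin{lemma}\label{l:follow}\textbf{The skeleton follows the plan.}
Let $m_j(I)$ be the number of level-$j$ skeleton nodes that meet an interval $I$. There is an absolute constant $C_1$ such that, for all $j\le J_{i_0}$ and all $I$,
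\[
|m_j(I)-w_j(I)|\le\tfrac12w_j(I)+C_1 .
\]
\end{lemma}

\begin{proof}
We prove the bound with a coefficient $\eta_j\le\frac12$ in place of $\frac12$, by induction from $\eta_0=0$. Let $I_1,\dots,I_q$ be the components of $I\cap Z_j$. By \eqref{e:comp}, $q\le2+w_j(I)/B_j$. The interval $I$ meets at most $2+m_j(I)/B_j$ runs. By the grouping rule, for an absolute constant $C'$,
\[
\Bigl|m_{j+1}(I)-\tfrac14\Bigl(m_j(I)+\sum_rm_j(I_r)\Bigr)\Bigr|\le C'\bigl(1+q+m_j(I)/B_j\bigr).
\]
Also $w_{j+1}(I)=\frac14(w_j(I)+\sum_rw_j(I_r))$. Applying the induction hypothesis to $I$ and to each $I_r$ gives
\[
|m_{j+1}(I)-w_{j+1}(I)|\le\eta_jw_{j+1}(I)+\tfrac34C_1+3C'+C'C_1/B_j+O\bigl((C_1+C')\,w_j(I)/B_j\bigr).
\]
Take $C_1=16C'$, and take $i_0$ large enough that $B_j\ge C_1$. The additive terms then total at most $C_1$, and $\eta_{j+1}=\eta_j+O(1/B_j)$. Stage $i$ has $O(2^i)$ levels, so it adds $O(2^{-i})$ to $\eta$. For large $i_0$ the total is at most $\frac12$.
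\end{proof}

In particular, every level below $J_{i_0}$ has enough nodes to be divided into runs.

\begin{lemma}\label{l:update}\textbf{Maintaining the skeleton.}
The skeleton can be updated after each request so that $O(m+n+Q)$ nodes are created or removed in total. The nodes removed by an update are closed under taking ancestors.
\end{lemma}

\begin{proof}
It suffices to count created nodes. To \emph{regroup} a run is to replace all its parents. The part above $J_{i_0}$ is rebuilt after every request, at cost $O(1)$.

\emph{Moving a stage boundary.} Suppose that \eqref{e:stage} fails, and let $i$ be the largest index for which it does. We set $J_i,\dots,J_{i_0}$ anew. Let $j^*$ be one less than the smaller of the old and new values of $J_i$. After updating the lower levels as described below, we regroup level $j^*$ and all higher levels from scratch.

By Lemma~\ref{l:follow}, this creates $O(4^{2^i}+N_J)$ nodes, where $J$ is the old value of $J_i$. This is at most a constant times the change in $N_J$ since $J$ was chosen. A level equals $J_i$ for at most one $i$ at a time, so the total is $O(Q)$ by Lemma~\ref{l:budget}(b).

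\emph{Local changes.} The other levels are updated from the bottom up. Consider an interval added to or removed from $Z_j$, where $j$ is in stage $i$. It meets some number $u$ of consecutive level-$j$ nodes. By Lemma~\ref{l:follow}, $u$ is at most a constant times one plus its weight. We take the runs containing these nodes, together with a neighboring run if there is one, divide them into runs of the proper length, and regroup. This creates at most $u/2+O(B_j)$ consecutive nodes on the next level, which we treat in the same way. There are $O(2^i)$ higher levels, with runs of length $O(4^i)$. So the interval creates $O(u+8^i)$ nodes in all.

The terms $u$ are covered by Lemma~\ref{l:budget}(a), apart from $O(1)$ per interval. For the remaining $O(8^i)$ per interval, keep a credit of $\Nb_j^{1/20}$ on each component of $Z_j$. By \eqref{e:comp}, one credit pays for one interval. A flush spends the credits of the components it removes. A purchase that adds $f$ intervals absorbs the $f-1$ components between them, and can spend their credits. It needs only two more credits, and each is worth at most $c$.
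\end{proof}

\subsection{Hot keys}

Stage $i$ of the skeleton is a forest. Call its nodes of level $J_{i+1}$ \emph{atoms}, and its nodes of level $J_i$ \emph{roots}. The \emph{window} of a key $x$ in stage $i$ consists of the bucket containing leaf $x$ and the two neighboring buckets. If that bucket is the first or the last, $x$ has no window in this stage.

The actual tree is a stack of forests $F_{K-1},\dots,F_{i_0}$, with the top of the skeleton above them. Each $F_i$ has as many atoms and roots as stage $i$ of the skeleton. The roots of $F_{i+1}$ serve, in order, as the atoms of $F_i$. In each stage some keys are \emph{hot}, subject to three invariants.
\begin{enumerate}
\item Keys hot in the same stage have disjoint windows.
\item Outside these windows, $F_i$ has the shape of the skeleton. Within the window of a hot key, it has the same atoms and the same number of roots, and it differs in $O(2^i)$ nodes. The hot key lies between two of these roots.
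\item A key hot in stage $i<K-1$ is also hot in stage $i+1$.
\end{enumerate}
To \emph{evict} a key from stage $i$, we restore the shape of the skeleton in its windows in stages $i_0,\dots,i$, in this order, wherever it is hot.

\begin{lemma}\label{l:lift}\textbf{Lifting and evicting.}
Suppose that $x$ is hot in stage $i+1$, or that $i=K-1$. Suppose also that $x$ has a window in stage $i$ that is disjoint from those of the hot keys. Then $x$ can be made hot in stage $i$ at cost $O(2^i)$. Evicting a key from stage $i$ also costs $O(2^i)$.
\end{lemma}

\begin{proof}
View the window as a row of $r=O(2^i)$ trees, rooted at level $J_i-1$ and grouped under $q$ roots. Each of the three buckets contains three triples, so
\[
2q+9\le r\le4q-9 .
\]

The key $x$ lies between two atoms of $F_i$. Its position is within $O(2^i)$ atoms of its position in the skeleton, since both positions lie in its window in stage $i+1$. (For $i=K-1$ they coincide.) Each tree in the row has at least $2^{2^i-3}$ atoms. So at least $2^i-2$ of the trees lie entirely on each side of $x$.

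If $x$ lies inside one of the trees, split that tree at $x$, treating atoms as leaves. Then join each part to the neighboring tree on its side. The standard split and join operations~\cite{Meh84} create $O(2^i)$ nodes. The split gives parts no taller than the original tree. Each join gives either a tree of the right height, or a tree one level taller whose root has two children. In the second case we discard that root.

There are now $r_L$ trees to the left of $x$ and $r_R$ to its right, with $|r_L+r_R-r|\le1$. Grouping the two sides separately, we can obtain any number of roots from
\[
\lceil r_L/4\rceil+\lceil r_R/4\rceil\le(r+7)/4
\qquad\text{to}\qquad
\lfloor r_L/2\rfloor+\lfloor r_R/2\rfloor\ge(r-3)/2 .
\]
This range contains $q$, so we use exactly $q$ roots.

The higher forests keep their shape. Every other hot key of stage $i$ stays between the same two roots. By the third invariant, the hot keys of the higher stages are therefore undisturbed as well.

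The replaced roots are $O(2^i)$ consecutive nodes at depth $O(2^i)$, so they have $O(2^i)$ ancestors in all. By Lemma~\ref{l:cost}(b) the change costs $O(2^i)$, and so does undoing it. An eviction undoes at most one such change in each of the stages $i_0,\dots,i$.
\end{proof}

\subsection{StretchTree}\label{s:tree}

The StretchTree starts from the skeleton of the empty plan, with no hot keys. Building it from any initial red-black tree costs $O(n)$. Let $\rho(z)$ be the least index of a stage in which $z$ is hot, with $\rho(z)=K$ if there is none.

\paragraph{Search algorithm.} A search for $z$ proceeds as follows.
\begin{itemize}
\item \textbf{Find.} Walk from the root to $z$.
\item \textbf{Lift.} Do the following for $i=\rho(z)-1$ down to $i_0$. If $z$ has no window in stage $i$, it \emph{collides} with the sentinel on that side, and the lifting stops. Otherwise it collides with the hot keys whose windows meet its own, of which there are at most two. Evict them from stage $i$, and make $z$ hot there.
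\item \textbf{Request.} If there was a collision, take one in the deepest stage, say with $x$. Request the gap between $x$ and $z$.
\item \textbf{Update.} Evict every hot key whose window contains a bucket that Lemma~\ref{l:update} will regroup. The nodes that this lemma removes are now present in the actual tree, so we apply the update to both trees.
\end{itemize}

\begin{lemma}\label{l:collide}\textbf{Collisions and deficits.}
A request caused by a collision in stage $i$ has $2^{i-1}\le\delta=O(2^i)$.
\end{lemma}

\begin{proof}
The gap $G$ meets at most three buckets of stage $i$. By Lemma~\ref{l:follow}, $w_{J_i-1}(G)=O(2^i)$, so $\ell\le J_i+i+O(1)$. As $H-J_i\ge2^i$, the lower bound holds for large $i_0$.

If $i=K-1$, then $\delta\le H=O(2^i)$. Otherwise $z$ is hot in stage $i+1$, and no collision occurred there. So $x$ is a sentinel, or is also hot in stage $i+1$ with a disjoint window. In both cases $G$ contains a whole bucket of stage $i+1$. By Lemma~\ref{l:follow}, $w_{J_{i+1}-1}(G)\ge1$, and hence $\delta\le H-J_{i+1}+1=O(2^i)$.
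\end{proof}

We choose $i_0$ so that $2^{i_0-1}\ge\delta_0$. All requests then meet the assumption of Section~\ref{s:plan}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Use as potential a large constant times $\sum_x2^{\rho(x)}$. It is initially $O(n\log n)$. Evicting a key from stage $i$ raises it by $O(2^i)$.

\emph{Finding and lifting.} The key $z$ is at depth $O(2^{\rho(z)})$, and lifting it costs $O(2^{\rho(z)})$ apart from evictions. The drop in its potential pays for this, up to $O(1)$ if the lifting finishes and up to $O(2^i)$ if it stops in stage $i$. The evictions in the successive stages form a geometric series. By Lemma~\ref{l:collide}, the amortized cost is $O(1)$ if there is no request, and $O(\delta)$ otherwise.

\emph{Updates.} A regrouped bucket of stage $i$ lies in at most one window, and its $\Omega(2^i)$ parents are removed. So evictions cost $O(1)$ amortized per removed skeleton node. By Lemmas~\ref{l:cost}(b) and~\ref{l:update}, all updates together cost $O(m+n+Q)$.

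The expected total cost is thus $O(m+n\log n+\E[Q]+\E\sum\delta)$. By Lemmas~\ref{l:budget} and~\ref{l:deficit}, it remains to show that
\[
\sum_{\text{requests with }\delta\le20D}\sqrt{\delta D}=O(OPT(X)).
\]
Suppose first that $D=D(z)$, where $z=x_t$ is the searched key. Then the term is $O(D^{\max}_t)$.

Otherwise $D=D(x)$ for an evicted key $x$. Let $t$ be the time of its most recent search. Until it is searched again, $x$ is evicted from each stage at most once. So the requests assigned to $t$ in this way have $\delta=\Theta(2^i)$ for distinct values of $i$, and they have $\delta\le20D\le20D^{\max}_t$. Their terms sum to $O(D^{\max}_t)$. Lemma~\ref{l:deep} completes the proof.
\end{proof}

\section{Free Colors}\label{s:free}

Call a BST \emph{colorable} if some coloring makes it a red-black tree. A colorable algorithm pays only for pointer moves and rotations, and must end every search with a colorable tree. In this section, competitive ratios allow an additive term that depends only on the number of keys.

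\begin{theorem}\textbf{Free colors are as hard as the general conjecture.}
If some online colorable algorithm is $O(1)$-competitive against all offline colorable algorithms, then some online BST is $O(1)$-competitive against all offline BSTs.
\end{theorem}

\begin{proof}
Let $X$ be a sequence of searches on $k$ keys. Bose, Collette, Fagerberg and Langerman~\cite{BCFL12} proved that every BST algorithm can be simulated, with constant-factor overhead, by one whose tree always has height $O(\log k)$. Apply this to the optimal algorithm for $X$. Let $h=O(\log k)$ bound the number of keys above any leaf.

Attach at each of the $k+1$ leaves a perfect tree with $2h$ levels of new keys. Every tree in the resulting execution is colorable. Indeed, color the old keys black. In a perfect tree that hangs below $e\le h$ old keys, color its levels $2,4,\dots,2e$ red, counting from its root, and color the rest black. Every path then has $2h$ black nodes.

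So on the enlarged key set, the colorable optimum for $X$ is at most a constant times the unrestricted optimum on $k$ keys. The assumed online algorithm meets this bound as well. It remains to remove the new keys.

The pairs (visited key, time) of a BST execution form an arborally satisfied set~\cite{DHIKP09}. Merge the column of each new key into that of a neighboring old key. Merging consecutive columns preserves arboral satisfaction~\cite{CCS23}, adds no points, and can be done online. Finally, an arborally satisfied superset of the searches that is produced online can be realized by an online BST with constant-factor overhead~\cite{DHIKP09}.
\end{proof}

\end{document}
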